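\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\def\a{\mathfrak a}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\n{\mathfrak n}
\def\z{\mathfrak z}
\def\kk{\mathbf k}
\def\KK{\mathbf K}
\def\PP{\mathscr P}
\def\OO{\mathscr O}
\def\FF{\mathscr F}
\def\MM{\mathscr M}
\def\VV{\mathbb V}

\title{QUANTUM SHIFT OF ARGUMENT FOR ALL LIE ALGEBRAS AND A FEIGIN--FRENKEL THEOREM FOR ADAPTED PAIRS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\a$ be a finite dimensional Lie algebra in characteristic zero and let $\mu\in\a^*$. The Taylor components at $\mu$ of the coadjoint invariants generate a Poisson commutative subalgebra of $S(\a)$, the shift of argument algebra. We show that for \textit{every} $\a$ and every regular $\mu$ its elements lift to pairwise commuting elements of $U(\a)$. This solves Vinberg's quantization problem at regular $\mu$ whenever the shift of argument algebra is polynomial or maximal. We then extend the Feigin--Frenkel theorem on the centre at the critical level. If $\a$ is algebraic, has no proper semi-invariants and has a Weierstrass section made of regular elements, then this centre is freely generated by the derivatives of lifts of the basic invariants. Through the adapted pairs of Joseph, the second result applies to all truncated biparabolic subalgebras in type $A$.
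\end{abstract}

\section{Introduction.}

We work over an algebraically closed field $\kk$ of characteristic zero. The letter $\a$ denotes a finite dimensional Lie algebra over $\kk$, of index $\ell$ and of dimension $N=\ell+2m$.

\subsection{Aims.}\label{aims}

The work of Fauquant-Millet and Joseph shows that theorems which seem to depend on a Weyl group and a principal triple can survive without them. Chevalley's polynomiality theorem holds for most truncated biparabolic subalgebras \cite{FJ0,J0}. Kostant's slice theorem holds for all of them in type $A$ \cite{J1}, and the base points of the slices so constructed are restrictions of regular nilpotent elements \cite{FJ}.

For semisimple Lie algebras these two theorems lead to two deeper ones. The first is the description by Feigin and Frenkel \cite{FF2} of the centre of the vacuum module at the critical level. The second is the quantization of the shift of argument algebras \cite{R,FFT}. It is natural to ask how far they extend, all the more so since adapted pairs were introduced in a study of shift of argument \cite{JL}.

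We show that the shifts at a regular point have commuting lifts with no hypothesis at all on $\a$. We also show that the Feigin--Frenkel theorem needs no more than the slice given by an adapted pair.

\subsection{Slices.}\label{slices}

Write $Y(\a)$ for the algebra of invariants in $S(\a)=\kk[\a^*]$. A form $\xi\in\a^*$ is regular if its stabilizer $\a^\xi$ has dimension $\ell$. An affine subspace $\Sigma=\eta+V$ of $\a^*$ is a Weierstrass section if restriction $Y(\a)\to\kk[\Sigma]$ is bijective. We shall use the following condition.

\medskip
\noindent\textbf{(W)} \textit{The Lie algebra $\a$ is algebraic, every semi-invariant in $S(\a)$ is invariant, and there is a Weierstrass section consisting of regular elements.}
\medskip

An adapted pair $(h,\eta)$ consists of $h\in\a$ and a regular $\eta\in\a^*$ with $h.\eta=-\eta$. Suppose that $\a$ is algebraic, that it has no proper semi-invariants and that $Y(\a)$ is polynomial. Then the existence of an adapted pair implies (W), by \cite[Cor.~2.3]{JS} and \cite[7.8]{J2}; see \cite[1.3]{FJ}.

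\subsection{Shift of Argument.}\label{shift}

Let $\widehat S_\mu$ be the completion of $S(\a)$ at $\mu\in\a^*$. Call $f\in\widehat S_\mu$ a formal invariant if $\{x,f\}=0$ for all $x\in\a$. Let $\MM_\mu\subset S(\a)$ be generated by the homogeneous components of the series $\xi\mapsto f(\mu+\xi)$, where $f$ runs over the formal invariants. Using only $f\in Y(\a)$ gives a subalgebra $\MM^0_\mu$, generated by the derivatives $\partial_\mu^jf$. These are the Poisson commutative algebras of Mishchenko and Fomenko \cite{MF}; for the formal version see \cite{BZ}.

Vinberg \cite{V} asked, for semisimple $\a$, whether $\MM^0_\mu$ is the associated graded algebra of a commutative subalgebra of $U(\a)$. The question makes sense for any $\a$. Our first result (Theorem \ref{main}) is the following.

\medskip
\noindent\textbf{(A)} \textit{For every $\a$ and every regular $\mu\in\a^*$, there is a canonical commutative subalgebra $\mathscr A_\mu$ of $U(\a)$ with $\gr\mathscr A_\mu\supset\MM_\mu$.}
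\medskip

It follows that each graded polynomial subalgebra of $\MM_\mu$ is exactly the associated graded algebra of a commutative subalgebra. This applies to $\MM^0_\mu$ whenever $Y(\a)$ is polynomial and there are no proper semi-invariants.

\subsection{The Critical Level.}\label{level}

Set $\kappa(x,x')=-\frac12\tr(\ad x\ad x')$. By an $\widehat\a$-module we mean a space with operators $x[n]$ ($x\in\a$, $n\in\mathbb Z$), linear in $x$, such that
$$[x[n],x'[n']]=[x,x'][n+n']+n\,\delta_{n+n',0}\,\kappa(x,x').$$
The vacuum module $\VV$ is generated by a vector subject only to being killed by the $x[n]$ with $n\geq0$. We identify it with $U(t^{-1}\a[t^{-1}])$. Let $T$ be the derivation of this algebra with $Tx[-n]=n\,x[-n-1]$. The centre $\z(\widehat\a)$ is the space of vectors killed by all $x[n]$ with $n\ge0$. It is a $T$-stable commutative subalgebra; see \cite[3.3]{Fr}, where the argument does not use simplicity. Our second result (Theorem \ref{FF}) is the following.

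\medskip
\noindent\textbf{(B)} \textit{Under {\rm(W)}, the free homogeneous generators of $Y(\a)$ lift to elements $S_1,\dots,S_\ell$ of $\z(\widehat\a)$, and the $T^nS_i$ with $n\geq0$ freely generate $\z(\widehat\a)$.}

\subsection{Earlier Work and Limits.}

Vinberg's problem was solved for classical Lie algebras and regular semisimple $\mu$ by Nazarov and Olshanski \cite{NO}; see also Tarasov \cite{T}. For all semisimple $\a$ and regular $\mu$ it was solved by Rybnikov \cite{R} and by Feigin, Frenkel and Toledano Laredo \cite{FFT}, using \cite{FF2}.

Outside the reductive case, the results known to us concern particular families built from a reductive algebra. The main ones are centralizers of nilpotent elements, treated under suitable hypotheses by Arakawa and Premet \cite{AP}, and Takiff algebras, for which see Molev \cite{Mo}. For arbitrary $\a$, Yakimova \cite{Y} constructed commutative subalgebras of $U(\a)$ of maximal transcendence degree. Her inductive method does not aim at lifting $\MM_\mu$.

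Several of our tools are borrowed. For semisimple $\a$ the induced module of Section \ref{secI} comes from \cite{FFT}. Section \ref{secF} follows the construction of Wakimoto modules by Feigin and Frenkel \cite{FF1,Fr}, in the irregular form of \cite{FFT,Fe}. That its anomaly is a second Chern character is known from the theory of chiral differential operators \cite{GMS}. Passing through solvable polarizations of generic forms is the strategy of Duflo's theorem on the centre of $U(\a)$, and \ref{density} refines the usual existence proof \cite[1.12, 10.4]{D}. We do not use the Feigin--Frenkel theorem itself.

Two points remain open. We do not prove that $\gr\mathscr A_\mu=\MM_\mu$ for every $\a$. We treat singular $\mu$ only under (W).

\section{Outline of Proof.}

\subsection{An Endomorphism Algebra.}

A form $\mu$ defines a character of $t\a[t]$, hence an induced $\widehat\a$-module. Its endomorphisms act on a quotient isomorphic to $U(\a)$. For (A) it is enough to show that they commute, and that every classical invariant is the symbol of one of them. In Section \ref{secI} we express the obstructions to this as polynomial identities in $\mu$. They can therefore be checked at the generic point of $\a^*$.

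\subsection{The Generic Point.}

In Section \ref{secP} we find at the generic point a solvable polarization $\p$ whose non-zero weights on $\p$ and on $\a/\p$ are opposite. It realizes $\a$ by first order differential operators depending on $\ell$ parameters.

In Section \ref{secF} we replace all the variables by fields. The anomaly is quadratic in the weights of $\a/\p$, so it is half of the corresponding expression for $\a$. This produces the level $\kappa$. The resulting Fock space is isomorphic to the induced module, and the modes of the $\ell$ parameters are the required endomorphisms. We deduce (A) in Section \ref{secM}.

\subsection{The Role of the Slice.}

The obstructions to (B) are cocycles of $\a[t]$ with values in functions of arcs in $\a^*$. The result on the induced module shows that they vanish on stabilizers. A Weierstrass section then lets us integrate them along orbits without creating poles. This is done in Section \ref{secW}.

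\section{The Induced Module.}\label{secI}

From here to the end of Section \ref{secM}, the Lie algebra $\a$ is arbitrary and $\mu\in\a^*$ is regular.

\subsection{Three Base Rings.}\label{rings}

Near $\mu$ the Hamiltonian vector fields span an involutive distribution of constant rank $2m$. By the formal Frobenius theorem (see \cite{BZ}) there are formal invariants $f_1,\dots,f_\ell$ whose differentials at $\mu$ form a basis of $\a^\mu$. Let $u_1,\dots,u_{2m}$ be a basis of a complement to $\a^\mu$ in $\a$.

We consider three pairs $(R,\lambda)$, where $R$ is a commutative $\kk$-algebra and $\lambda:\a\to R$ is linear.
\begin{enumerate}
\item[(a)] $R=\kk$ and $\lambda=\mu$.
\item[(b)] $R=\widehat S_\mu$ and $\lambda$ is the inclusion.
\item[(c)] $R=\KK$, an algebraic closure of the fraction field of $\widehat S_\mu$, with the same $\lambda$.
\end{enumerate}
Thus (b) specializes to (a) and embeds in (c). In (c), $\lambda$ lies over the generic point of $\a^*$.

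A formal function at $\lambda$ is a power series $g(\lambda+\zeta)$ in the coordinates of $\zeta\in\a^*$, with coefficients in $R$. Differentials are taken with respect to $\zeta$, and $\{g,g'\}(\xi)=\langle\xi,[dg(\xi),dg'(\xi)]\rangle$. Taylor's formula makes each $f_i$ a Poisson central formal function at $\lambda$. In all three cases the $df_i(\lambda)$ and the $u_j$ form a basis of $R\otimes\a$, and the matrix $(\lambda([u_i,u_j]))$ is invertible over $R$.

\subsection{The Filtration.}\label{filt}

Set $\n=t\a[t]$, and set $\bar x[r]=x[r]-\delta_{r,1}\lambda(x)$ for $r\geq1$. The operators $\bar x[r]$ define an action of $\n$ on any $\widehat\a$-module over $R$.

Let $I_R$ be the $\widehat\a$-module over $R$ generated by a vector $\mathbf 1$ with the relations $\bar x[r]\mathbf 1=0$. It is free of rank one over $R\otimes U(\a[t^{-1}])$. Call $w\in I_R$ a \textit{Whittaker vector} if all the $\bar x[r]$ kill it. Evaluation at $\mathbf 1$ identifies the algebra $\End I_R$ of $R$-linear module endomorphisms with the space of Whittaker vectors.

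Let $F_d$ be the $R$-span of the vectors
$$x^1[1-n_1]\cdots x^s[1-n_s]\mathbf 1,\qquad n_i\geq1,\quad n_1+\dots+n_s\leq d,$$
and write $\sigma_d:F_d\to F_d/F_{d-1}$ for the symbol map. Then $F_d=0$ for $d<0$. By the Poincar\'e--Birkhoff--Witt theorem, $\PP_R:=\gr I_R$ is a polynomial $R$-algebra. Its generators are the elements $x_n=\sigma_n(x[1-n]\mathbf 1)$ of degree $n\geq1$, with $x$ in a basis of $\a$.

Put $x_0=\lambda(x)$, and $x_n=0$ for $n<0$. Define the universal arc through $\lambda$ by
$$\langle\xi(z),x\rangle=\sum_{n\geq0}x_nz^n.$$
For a formal function $g$ write $g(\xi(z))=\sum_{n\ge0} g_nz^n$. The element $g_n\in\PP_R$ is homogeneous of degree $n$.

\begin{lemma}\leavevmode
\begin{enumerate}
\item[(i)] For all $n\in\mathbb Z$, the operator $x[1-n]$ maps $F_d$ to $F_{d+n}$ and induces multiplication by $x_n$.
\item[(ii)] For $r\geq1$, the operator $\bar x[r]$ maps $F_d$ to $F_{d-r}$. It induces the derivation $D(xt^r)$ of $\PP_R$ which sends $x'_n$ to $[x,x']_{n-r}$.
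\end{enumerate}
\end{lemma}

\begin{proof}
For $n\geq1$, (i) holds by definition. For $n\leq0$ it follows from (ii). We prove (ii) on monomials by induction on their length, using
$$\bar x[r]\,x'[1-n]w=x'[1-n]\,\bar x[r]w+[x,x'][1-(n-r)]w+r\,\delta_{n-r,1}\,\kappa(x,x')w .$$
If $w\in F_{d-n}$, the last term lies in $F_{d-r-1}$. The other two terms give the Leibniz rule.
\end{proof}

In particular the symbol of a Whittaker vector lies in the algebra of invariants $\PP_R^\n$.

\subsection{Invariants and Cocycles.}\label{classical}

Set $\mathscr N=t(\PP_R\otimes\a)[[t]]$. Extend $D$ to $\mathscr N$ termwise and $\PP_R$-linearly; on a given polynomial only finitely many terms act non-trivially. For $X\in\mathscr N$ and a formal function $g$ we have
$$D(X)\,g(\xi(z))=\langle\xi(z),[X(z),dg(\xi(z))]\rangle.\eqno(*)$$
We say that a $1$-cocycle $c:\n\to\PP_R$ has degree $d$ if each $c(xt^r)$ is homogeneous of degree $d-r$. It then vanishes for $r>d$, so it extends to $\mathscr N$ in the same way.

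\begin{lemma}\leavevmode
\begin{enumerate}
\item[(i)] The elements $f_{i,n}$ and $u_{j,n}$ with $n\geq1$ freely generate $\PP_R$, and $\PP_R^\n=R[f_{i,n}]$.
\item[(ii)] A cocycle $c$ of degree $d$ is a coboundary if and only if $c\bigl(t^r\,df_i(\xi(t))\bigr)=0$ for all $i$ and all $r\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo polynomials in variables of smaller degree, $f_{i,n}$ equals $(df_i(\lambda))_n$. This gives the first assertion.

The matrix $(\langle\xi(t),[u_i,u_j]\rangle)$ is invertible over $\PP_R[[t]]$. So the span of the $u_j$ over this ring has a basis $u^1,\dots,u^{2m}$ with $\langle\xi(t),[u^i,u_j]\rangle=\delta_{ij}$. Every element of $\mathscr N$ is uniquely a series in the $t^ru^j$ and the $t^rdf_i(\xi(t))$, for $r\geq1$, with coefficients in $\PP_R$. By $(*)$ the $f_{i,n}$ are invariant, and
$$D\bigl(t^rdf_i(\xi(t))\bigr)=0,\qquad D(t^ru^j)=\partial/\partial u_{j,r}.$$
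This proves (i) and the necessity in (ii).

Suppose that the condition in (ii) holds. Consider the $1$-form
$$\alpha=\sum_{j,r}c(t^ru^j)\,du_{j,r}$$
of $\PP_R$ relative to $R[f_{i,n}]$. The sum is finite, and $c(X)=\alpha(D(X))$ for all $X\in\mathscr N$. The cocycle identity says that $d\alpha(D(X),D(X'))=0$ for $X,X'\in\n$. By linearity this holds on $\mathscr N$, so $d\alpha=0$. By the Poincar\'e lemma for polynomial rings, $\alpha=ds$ for some $s\in\PP_R$. Then $c(X)=D(X)s$.
\end{proof}

\subsection{Obstructions.}\label{obstr}

Say that $w\in I_R$ has \textit{defect at most $d$} if $\bar x[r]w\in F_{d-r}$ for all $x\in\a$ and $r\geq1$. In that case
$$c_{w,d}(xt^r)=\sigma_{d-r}(\bar x[r]w)$$
is a cocycle of degree $d$. The vectors of defect at most $0$ are the Whittaker vectors. Say that \textit{invariants lift over $R$} if every homogeneous element of $\PP_R^\n$ is the symbol of a Whittaker vector.

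\begin{lemma}\leavevmode
\begin{enumerate}
\item[(i)] If invariants lift over $R$, then every $c_{w,d}$ is a coboundary.
\item[(ii)] If invariants lift over $\KK$, then they lift over $\widehat S_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $w\in F_n$ with $n>d$. Then $\sigma_n(w)$ is invariant. Subtracting a Whittaker vector moves $w$ into $F_{n-1}$ and does not change $c_{w,d}$. So we may assume that $w\in F_d$, and then $c_{w,d}$ is the coboundary of $\sigma_d(w)$.

(ii) Take $R=\widehat S_\mu$. Let $w\in F_n$ have invariant symbol, so that its defect is at most $n-1$. Suppose that its defect is at most $d$, where $0<d<n$. By (i), $c_{w,d}$ is a coboundary over $\KK$. Since $\PP_R\subset\PP_\KK$, Lemma \ref{classical}(ii) shows that it is the coboundary of some $s\in\PP_R$. We may take $s$ homogeneous of degree $d$. Subtracting from $w$ a lift of $s$ in $F_d$ makes the defect at most $d-1$ and preserves $\sigma_n(w)$. Repeating this gives a Whittaker vector.
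\end{proof}

\section{Balanced Polarizations.}\label{secP}

\subsection{Density.}\label{density}

A polarization at $\xi\in\a^*$ is a subalgebra $\p$ which is a maximal isotropic subspace for the form $\xi([\cdot,\cdot])$. Call it \textit{balanced} if it is solvable and its non-zero Jordan--H\"older weights on $\p$ are the negatives of those on $\a/\p$, counted with multiplicity.

\begin{lemma}
The forms admitting a balanced polarization are dense in $\a^*$.
\end{lemma}

\begin{proof}
We use induction on $\dim\a$. The set in question is stable under non-zero scalars. Hence, when it is dense, it also meets each affine hyperplane avoiding the origin in a dense subset.

\textit{Case 1. There is an abelian ideal $\mathfrak i$ which is not central or has dimension at least $2$.} Take a non-zero $\eta\in\mathfrak i^*$ whose stabilizer $\a_1$ in $\a$ has minimal dimension. Such $\eta$ form a dense open set. The kernel $\mathfrak i_0$ of $\eta$ is an ideal of $\a_1$. The quotient $\overline\a=\a_1/\mathfrak i_0$ has smaller dimension than $\a$, and $\mathfrak i/\mathfrak i_0$ is central in it.

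As $\xi$ runs over the extensions of $\eta$ to $\a$, the induced form $\overline\xi$ runs over an affine hyperplane of $\overline\a^*$ avoiding the origin. So it suffices to show that the inverse image $\p$ of a balanced polarization at $\overline\xi$ is a balanced polarization at $\xi$.

The subalgebra $\p$ is solvable and isotropic, and it contains $\mathfrak i$. Its orthogonal thus lies in $\a_1$, and so equals $\p$. It remains to compare the weights on $\mathfrak i_0$ with those on $\a/\a_1\cong\a.\eta$.

Take $x\in\a_1$ and $\eta'\in\mathfrak i^*$. As $\dim\a_1$ is minimal, the stabilizers form a vector bundle near $\eta$. Hence some series $x+sx'+\cdots$ stabilizes $\eta+s\eta'$, and this gives $x.\eta'=-x'.\eta$. Thus $\a_1$ acts trivially on $\mathfrak i^*/\a.\eta$. It also acts trivially on $\mathfrak i/\mathfrak i_0$. So the non-zero weights of $\p$ on $\a/\a_1$ are the negatives of those on $\mathfrak i_0$.

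\textit{Case 2. Every abelian ideal is central and has dimension at most $1$.} Let $\mathfrak m$ be the largest nilpotent ideal. If $\mathfrak m$ is abelian, then it is central. It contains the derived algebra of the radical, so the radical is nilpotent and equals $\mathfrak m$. Thus $\a$ is reductive, and Borel subalgebras provide balanced polarizations at the regular semisimple forms.

Suppose that $\mathfrak m$ is not abelian. If its nilpotency class were at least $3$, the last but one non-zero term of its lower central series would be an abelian ideal of dimension at least $2$. So $\mathfrak m$ is a Heisenberg algebra, and its centre is central in $\a$.

Take $\eta\in\mathfrak m^*$ non-zero on this centre. Let $\a_1$ be its stabilizer in $\a$ and set $E=\ker\eta$. Then $\a=\a_1\oplus E$, and this sum is orthogonal for every extension $\xi$ of $\eta$. Moreover $E$ is a symplectic $\a_1$-module. As before, $\xi|_{\a_1}$ runs over an affine hyperplane avoiding the origin, so we may assume that it has a balanced polarization $\p_1$.

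By Lie's theorem $\p_1$ preserves a Lagrangian subspace $L$ of $E$. Then $\p=\p_1\oplus L$ is a solvable polarization at $\xi$. All its weights on $\a$ vanish on $L$, and $E/L\cong L^*$ as a $\p_1$-module. Hence $\p$ is balanced.
\end{proof}

\subsection{The Generic Form.}\label{generic}

For regular $\xi$, a balanced polarization gives, by Lie's theorem, a basis $e_1,\dots,e_N$ of $\a$ with the following properties.
\begin{itemize}
\item The span $\p$ of $e_{m+1},\dots,e_N$ is isotropic for $\xi$.
\item There are $\chi_i\in\p^*$ with $[x,e_i]\equiv\chi_i(x)e_i$ modulo $e_{i+1},\dots,e_N$, for all $x\in\p$.
\item The list $(\chi_{m+1},\dots,\chi_N)$ is a permutation of $(-\chi_1,\dots,-\chi_m,0,\dots,0)$.
\end{itemize}
These conditions define a closed subvariety of $\a^*\times GL(\a)$, which dominates $\a^*$ by Lemma \ref{density}. It therefore has a $\KK$-point over the form $\lambda$ of \ref{rings}(c). We fix such a point. Until the end of Section \ref{secF}, $\lambda$ denotes this form and $\p\subset\a_\KK$ the resulting polarization.

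\subsection{The Formal Homogeneous Space.}\label{homog}

We recall the usual formulas for the action of $\a$ on the formal space of right cosets of $\exp\p$. Let $y_1,\dots,y_m$ be variables and write $\partial_i=\partial/\partial y_i$. In the formal group of $\a_\KK$ set $\gamma=\exp(\sum_{i\le m} y_ie_i)$. Put $\omega_i=(\partial_i\gamma)\gamma^{-1}\in\a_\KK[[y]]$. Since $\omega_i(0)=e_i$, there is for each $x\in\a$ a unique decomposition
$$\Ad(\gamma)x=\theta_x+\sum_{i=1}^mP^i_x\,\omega_i,\qquad\theta_x\in\p[[y]],\quad P^i_x\in\KK[[y]].$$
Set $P_x=\sum_iP_x^i\partial_i$.

Let $(E,\rho)$ be a finite dimensional $\p$-module. Formal $E$-valued functions on the group which are equivariant on the left under $\exp\p$ are determined by their values at $\gamma$. The left invariant vector field $x$ acts on them by $P_x+\rho(\theta_x)$. This is therefore a representation of $\a$ on $E[[y]]$. In particular $[P_x,P_{x'}]=P_{[x,x']}$.

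A \textit{matrix cocycle} is a $\kk$-linear map $x\mapsto A_x\in\mathfrak{gl}_r(\KK[[y]])$ such that $x\mapsto P_x+A_x$ is a representation. Two matrix cocycles are \textit{equivalent} if these representations are conjugate under $GL_r(\KK[[y]])$. We need three examples.

\begin{enumerate}
\item[(1)] The constant matrices $\ad x$, taken in a $\kk$-basis of $\a$, form a matrix cocycle. The map $\psi\mapsto\Ad(\gamma)\psi$ is an equivalence with the cocycle attached to $E=\a_\KK$. In the basis $(e_i)$ the latter is triangular, with diagonal entries $\chi_i(\theta_x)$ for $1\leq i\leq N$.

\item[(2)] The action of $\a$ on vector fields by the bracket gives the cocycle $J_x=-(\partial_jP^i_x)_{i,j}$. Consider the $\KK[[y]]$-linear isomorphism $\partial_i\mapsto\omega_i\bmod\p$. It sends $P_{x'}$ to $\Ad(\gamma)x'\bmod\p$. The $P_{x'}$ generate the module of vector fields, so by (1) this is an equivalence with the cocycle attached to $E=\a_\KK/\p$. The latter is triangular, with diagonal entries $\chi_i(\theta_x)$ for $1\leq i\leq m$.

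\item[(3)] Set $h_x=\lambda(\theta_x)+P_x\bigl(\sum_{i\le m}\lambda(e_i)y_i\bigr)$. Since $\lambda$ is a character of $\p$, this is a cocycle of size one. It satisfies $h_x(0)=\lambda(x)$.
\end{enumerate}

\subsection{Transverse Parameters.}\label{param}

Choose $\nu_1,\dots,\nu_\ell\in\a^*$ spanning a complement to $\a_\KK.\lambda$ in $\a_\KK^*$. The constant vector fields $\partial_{\nu_j}$ are commuting derivations of $\widehat S_\mu$. They extend uniquely to commuting derivations of $\KK$. Hence
$$\tau=\exp\Bigl(\sum_jb_j\partial_{\nu_j}\Bigr):\KK\longrightarrow\KK[[b_1,\dots,b_\ell]]$$
is a homomorphism of $\kk$-algebras.

Set $\OO=\KK[[y,b]]$. Applying $\tau$ to coefficients gives a $\kk$-algebra homomorphism $\KK[[y]]\to\OO$ which commutes with the $\partial_i$. Apply it to the $P_x^i$, and to all the cocycles and equivalences of \ref{homog}, keeping the same notation. Those statements now hold over $\OO$. The matrices $\ad x$ are unchanged, and
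$$h_x|_{y=0}=\lambda(x)+\sum_jb_j\nu_j(x).$$

Introduce variables $p_1,\dots,p_m$. Give $\KK[[y,p,b]]$ the standard Poisson bracket, with $\{p_i,y_j\}=\delta_{ij}$ and with the $b_j$ central. Set
$$\Phi_x=h_x+\sum_iP_x^i\,p_i .$$

\begin{lemma}
The substitution $x\mapsto\Phi_x$ is a Poisson isomorphism from the algebra of formal functions at $\lambda$ onto $\KK[[y,p,b]]$. It sends each $f_i$ into $\KK[[b]]$.
\end{lemma}

\begin{proof}
We have $\Phi_x(0)=\lambda(x)$ and $\{\Phi_x,\Phi_{x'}\}=\Phi_{[x,x']}$. View $\Phi$ as a formal map to $\a^*_\KK$. Evaluating the last identity at the origin shows that each form $\lambda([x,\cdot])$ lies in the image of $d\Phi(0)$. This image also contains the $\nu_j$. So $d\Phi(0)$ is surjective, and it is bijective as $N=2m+\ell$. The last assertion holds because $\KK[[b]]$ is the Poisson centre.
\end{proof}

\section{Free Fields.}\label{secF}

\subsection{The Fock Space.}\label{fock}

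Let $\FF$ be the polynomial $\KK$-algebra on variables $y_{i,n}$, $p_{i,n}$, $b_{j,n}$ with $n\geq1$, graded so that each of them has degree $n$. These variables act on $\FF$ by multiplication. For $n\leq0$ set
$$p_{i,n}=\partial/\partial y_{i,1-n},\qquad y_{i,n}=-\partial/\partial p_{i,1-n},\qquad b_{j,n}=0 .$$
We call all these operators modes. \textit{A mode of index $n$ has degree $n$ if $n\geq1$, and degree $n-1$ if $n\leq0$.} Form the fields
$$y_i(z)=\sum_{n\in\mathbb Z}y_{i,n}z^n,\qquad p_i(z)=\sum_{n\in\mathbb Z}p_{i,n}z^{n-2},\qquad b_j(z)=\sum_{n\geq1}b_{j,n}z^n.$$
Then $[p_i(z),y_j(w)]=\delta_{ij}\,\delta(z-w)$, where $\delta(z-w)=\sum_{n\in\mathbb Z}z^{-n-1}w^n$. The other commutators vanish.

Let $g$ be a monomial of degree $M$ in $y$ and $b$. By the degree rule, $g(y(z),b(z))$ sends a vector of degree $e$ into $z^{M-e}\FF[[z]]$. Hence
$$g(z):=g(y(z),b(z),z):\FF\longrightarrow\FF((z))$$
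is defined for every $g\in\OO[t^{\pm1}]$. Moreover each coefficient of $g(z)$, applied to vectors of bounded degree, involves only finitely many Taylor coefficients of $g$. So the identities below need only be checked for polynomials.

Let $\Omega^1$ be the free $\OO[t^{\pm1}]$-module on $dy_i$, $db_j$ and $dt$. Let $\overline\Omega$ be its quotient by the exact forms. The rule
$$\oint g_1\,dg_2=\Res_z\,g_1(z)\,\partial_zg_2(z)$$
defines a map $\overline\Omega\to\End_\KK\FF$, whose image consists of commuting operators.

\subsection{Commutators.}\label{wick}

Write $p_i(z)=p_i(z)_++p_i(z)_-$, where the first term contains the non-negative powers of $z$. Use the normal ordering ${:}\,g\,p_i(z){:}=p_i(z)_+\,g+g\,p_i(z)_-$. For a vector field $P=\sum_iP^i\partial_i$ with $P^i\in\OO[t^{\pm1}]$, set
$$P(z)=\sum_i{:}P^i(z)p_i(z){:}\,,\qquad\widehat P=\Res_zP(z).$$
Let $L_P$ denote the Lie derivative on $\overline\Omega$.

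\begin{lemma}
For such vector fields $P,Q$ and for $\alpha\in\overline\Omega$ one has
$$\Bigl[\widehat P,\oint\alpha\Bigr]=\oint L_P\alpha,\qquad
[\widehat P,\widehat Q]=\widehat{[P,Q]}-\oint\sum_{i,j}\partial_iQ^j\,d(\partial_jP^i).$$
\end{lemma}

\begin{proof}
The first formula follows from $[\widehat P,g(w)]=(Pg)(w)$.

The second is Wick's formula; compare \cite[Ch.~5]{Fr}. Put $\Delta=\sum_{n\geq0}z^{-n-1}w^n$. Move the factors $p_+$ to the left and the factors $p_-$ to the right. With summation over $i$ and $j$, this gives
\begin{align*}
P(z)Q(w)={}&{:}P^i(z)Q^j(w)p_i(z)p_j(w){:}-\Delta^2\,(\partial_jP^i)(z)\,(\partial_iQ^j)(w)\\
&+\Delta\bigl({:}P^i(z)(\partial_iQ^j)(w)p_j(w){:}-{:}(\partial_jP^i)(z)Q^j(w)p_i(z){:}\bigr).
\end{align*}
The product $Q(w)P(z)$ is given by the same expression, with $\Delta$ replaced by the other expansion $\Delta'$ of $(z-w)^{-1}$. Now $\Delta-\Delta'=\delta(z-w)$ and $\Delta^2-\Delta'^2=\partial_w\delta(z-w)$. Subtracting and taking both residues gives the result.
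\end{proof}

\subsection{The Anomaly.}\label{anomaly}

Let $A$ be a matrix cocycle over $\OO$. For $X=x\phi\in\a[t^{\pm1}]$ put $P_X=\phi P_x$ and $A_X=\phi A_x$, and extend linearly. Then $\a[t^{\pm1}]$ acts on $\overline\Omega$ by $L_X:=L_{P_X}$, and
$$A_{[X,X']}=P_X(A_{X'})-P_{X'}(A_X)+[A_X,A_{X'}].\eqno(*)$$
Define
$$C_A(X,X')=\tr(A_{X'}\,dA_X)\in\overline\Omega.$$

For a linear map $\beta:\a[t^{\pm1}]\to\overline\Omega$, set
$$\delta\beta(X,X')=L_X\beta(X')-L_{X'}\beta(X)-\beta([X,X']).$$
Call $\beta$ \textit{local} if $\beta(x\phi)=\phi\beta_x$, where $\beta_x\in\sum_i\OO\,dy_i+\sum_j\OO\,db_j$ is linear in $x$.

\begin{lemma}
If $A$ and $A'$ are equivalent, then $C_{A'}-C_A=\delta\beta$ for some local $\beta$.
\end{lemma}

\begin{proof}
Conjugation by $GL_r(\KK)$ does not change $C_A$. So we may assume that the equivalence is $\exp\Gamma$, where the entries of $\Gamma$ lie in the maximal ideal of $\OO$. Let $A^s$ be defined by
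$$P_x+A^s_x=e^{-s\Gamma}(P_x+A_x)e^{s\Gamma}.$$
We drop the superscript $s$ and denote $d/ds$ by a dot. Then $\dot A_X=P_X(\Gamma)+[A_X,\Gamma]$. Modulo exact forms,
$$\dot C_A(X,X')=\tr\bigl(\dot A_{X'}\,dA_X-\dot A_X\,dA_{X'}\bigr).$$
Put $\epsilon(X)=\tr(\Gamma\,dA_X)$. By $(*)$ and the invariance of the trace,
\begin{align*}
\delta\epsilon(X,X')&=\tr\bigl(P_X(\Gamma)\,dA_{X'}-P_{X'}(\Gamma)\,dA_X-\Gamma\,d[A_X,A_{X'}]\bigr)\\
&=\tr\bigl(\dot A_X\,dA_{X'}-\dot A_{X'}\,dA_X\bigr).
\end{align*}
Thus $\dot C_A=-\delta\epsilon$. Modulo exact forms we have $-\epsilon(x\phi)=\phi\tr(A_x\,d\Gamma)$, which is local.

Every Taylor coefficient occurring here is a polynomial in $s$. This includes the primitives of the exact forms that we discarded. We may therefore integrate from $s=0$ to $s=1$, and the lemma follows.
\end{proof}

\begin{cor}
There is a local $\beta$ such that $C_J=\frac12C_{\ad}+\delta\beta$.
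\end{cor}

\begin{proof}
Let $C_i$ be the expression attached to the cocycle $\chi_i(\theta_x)$ of size one. It is quadratic in $\chi_i$. For a triangular cocycle $A$, only the diagonal entries contribute to $C_A$. By the lemma and \ref{homog}(1),(2), up to coboundaries of local maps we have
$$C_{\ad}\equiv\sum_{i=1}^NC_i,\qquad C_J\equiv\sum_{i=1}^mC_i.$$
The first sum is twice the second, because $\p$ is balanced.
\end{proof}

\subsection{The Action.}\label{action}

Take $\beta$ as in the corollary, and define operators on $\FF$ by
$$x[n]=\widehat{t^nP_x}+\oint t^n\bigl(h_x\,t^{-2}dt+\beta_x\bigr).$$

\begin{lemma}
These operators make $\FF$ an $\widehat\a$-module. They commute with the $b_{j,r}$.
\end{lemma}

\begin{proof}
By \ref{homog}(3), the map $x\phi\mapsto\phi\,h_x\,t^{-2}dt$ is killed by $\delta$. So Lemma \ref{wick} gives
\begin{align*}
[x[n],x'[n']]-[x,x'][n+n']&=\oint(\delta\beta-C_J)(xt^n,x't^{n'})\\
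&=-\tfrac12\tr(\ad x\ad x')\oint t^{n'}d(t^n)\\
&=n\,\delta_{n+n',0}\,\kappa(x,x').
\end{align*}
The last assertion holds because the $b_{j,r}$ commute with all modes.
\end{proof}

\subsection{Identification with the Induced Module.}\label{ident}

\begin{prop}
Invariants lift over $\KK$, and the algebra $\End I_\KK$ is commutative.
\end{prop}

\begin{proof}
For $g\in\KK[[y,p,b]]$, let $g^{(n)}\in\FF$ be the coefficient of $z^n$ after the substitutions
$$y_i\mapsto\sum_{r\geq1}y_{i,r}z^r,\qquad p_i\mapsto\sum_{r\geq1}p_{i,r}z^r,\qquad b_j\mapsto\sum_{r\geq1}b_{j,r}z^r.$$
An isomorphism of formal neighbourhoods induces an isomorphism of their spaces of based arcs. So by Lemma \ref{param}, the rule $x_n\mapsto\Phi_x^{(n)}$ defines an isomorphism of graded algebras $\varphi:\PP_\KK\to\FF$. By Lemmas \ref{classical}(i) and \ref{param}, it sends $\PP_\KK^\n$ into $B:=\KK[b_{j,r}]$.

Expand $x[1-n]$ as a sum of products of modes. In the terms coming from $P_x$ and $h_x$ the indices add up to $n$. In those coming from $\beta_x$ they add up to $n-1$. The degree rule of \ref{fock} gives, for all $n\in\mathbb Z$,
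$$x[1-n]=\bigl(\text{multiplication by }\Phi_x^{(n)}\bigr)+\bigl(\text{operators of degree at most }n-1\bigr).$$

For $n\leq0$ this shows that the $\bar x[r]$ kill $1\in\FF$. We obtain a module homomorphism $I_\KK\to\FF$ sending $\mathbf 1$ to $1$. For $n\geq1$ it shows that this homomorphism respects the filtrations, with associated graded map $\varphi$. It is therefore an isomorphism of filtered modules.

Every element of $B$ is a Whittaker vector, by Lemma \ref{action}. Hence invariants lift. Conversely the top component of a Whittaker vector lies in $\varphi(\PP_\KK^\n)\subset B$. By induction on the degree, the vector itself lies in $B$. Thus every endomorphism is multiplication by an element of $B$.
\end{proof}

\section{Main Theorem.}\label{secM}

\subsection{Return to a Regular Form.}\label{endo}

\begin{prop}
For every regular $\mu$, invariants lift over $\kk$ and the algebra $\End I_\kk$ is commutative.
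\end{prop}

\begin{proof}
Take $R=\widehat S_\mu$. By Proposition \ref{ident} and Lemma \ref{obstr}(ii), invariants lift over $R$. The algebra $\End I_R$ embeds in $\End I_\KK$, so it is commutative.

We have $I_\kk=\kk\otimes_RI_R$. By Lemma \ref{classical}(i), the map $\PP_R^\n\to\PP_\kk^\n$ is onto. So every homogeneous invariant over $\kk$ is the symbol of the specialization of a Whittaker vector over $R$. By induction on the filtration degree, every Whittaker vector over $\kk$ is such a specialization. Hence the homomorphism $\End I_R\to\End I_\kk$ is onto.
\end{proof}

\subsection{Quantum Shift of Argument.}\label{main}

The quotient of $I_\kk$ by the images of the $x[-n]$ with $n\geq1$ is the left $\a$-module $U(\a)$. An endomorphism of $I_\kk$ induces on it the right multiplication by an element of $U(\a)$, namely the image of the corresponding Whittaker vector. These elements form a subalgebra, which we denote by $\mathscr A_\mu$. It depends on no choices.

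\begin{thm}
Let $\a$ be any finite dimensional Lie algebra over $\kk$ and let $\mu\in\a^*$ be regular.
\begin{enumerate}
\item[(i)] The algebra $\mathscr A_\mu$ is commutative and $\gr\mathscr A_\mu\supset\MM_\mu$.
\item[(ii)] Every subalgebra of $\MM_\mu$ which is freely generated by homogeneous elements is the associated graded algebra of a commutative subalgebra of $U(\a)$.
\item[(iii)] If $\MM_\mu$ is a maximal Poisson commutative subalgebra of $S(\a)$, then $\gr\mathscr A_\mu=\MM_\mu$ and $\mathscr A_\mu$ is a maximal commutative subalgebra of $U(\a)$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Commutativity follows from Proposition \ref{endo}. The projection $I_\kk\to U(\a)$ sends $F_n$ into the $n$-th term of the canonical filtration. Its associated graded map sends $x_1$ to $x$ and kills the $x_n$ with $n\geq2$. In other words it specializes $\xi(z)$ to $\mu+z\xi$.

Let $f$ be a formal invariant. By \ref{classical}$(*)$, the coefficient of $z^n$ in $f(\xi(z))$ is $\n$-invariant. By Proposition \ref{endo} it is the symbol of a Whittaker vector $w\in F_n$. The image of $w$ lies in $\mathscr A_\mu$. Its symbol in degree $n$ is the component of degree $n$ of $f(\mu+\xi)$.

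(ii) Lift the free generators to $\mathscr A_\mu$. The lifts commute, and the monomials in them have linearly independent symbols.

(iii) The associated graded algebra of any commutative subalgebra containing $\mathscr A_\mu$ is Poisson commutative and contains $\MM_\mu$. It therefore equals $\MM_\mu$, and both assertions follow.
\end{proof}

\subsection{Polynomial Invariants.}\label{poly}

\begin{cor}
Suppose that $S(\a)$ has no proper semi-invariants and that $Y(\a)$ is polynomial. Then for every regular $\mu$ there is a commutative subalgebra of $U(\a)$ with associated graded algebra $\MM_\mu^0$.
\end{cor}

\begin{proof}
Let $d_1,\dots,d_\ell$ be the degrees of the free homogeneous generators of $Y(\a)$. Let $e$ be the degree of the fundamental semi-invariant of $\a$. Under our hypotheses Joseph and Shafrir \cite[2.2, 7.2]{JS} prove that $\sum_id_i=\ell+m-e$, and that this number is the transcendence degree of $\MM_\mu^0$ for regular $\mu$.

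The algebra $\MM^0_\mu$ is generated by $\sum_id_i$ homogeneous derivatives of the generators. These are thus algebraically independent, and Theorem \ref{main}(ii) applies.
\end{proof}

\section{The Centre at the Critical Level.}\label{secW}

\subsection{The Vacuum Module.}\label{vacuum}

Grade $\VV$ by weight, giving $x[-n]$ weight $n$. Let $\VV_j$ be spanned by the products of at most $j$ generators, and write $\sigma^j$ for the symbol map of this filtration. The algebra $\gr\VV$ consists of the polynomial functions of an arc $\zeta(t)=\sum_{n\geq0}\zeta_nt^n$ in $\a^*$. Here the symbol of $x[-n-1]$ is $\langle\zeta_n,x\rangle$.

The action of $\a[t]$ preserves the filtration. On $\gr\VV$ it is induced by the coadjoint action on arcs. For $f\in S(\a)$ write $f(\zeta(t))=\sum_nf_{(n)}t^n$. Then $n!\,f_{(n)}=T^nf_{(0)}$.

We use the following standard facts, valid for any Lie algebra with an invariant symmetric form \cite[6.2]{LL}. The space $\VV$ is a vertex algebra. It acts by fields $\mathscr Y(v,z)$ on each $\widehat\a$-module in which every vector is killed by $x[n]$ for large $n$. The field of $x^1[-s_1-1]\cdots x^j[-s_j-1]$ is the normally ordered product of the $\partial_z^{s_i}x^i(z)/s_i!$, where $x(z)=\sum_nx[n]z^{-n-1}$. Finally
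$$[x[r],\mathscr Y(v,z)]=\sum_{s\geq0}\binom rs z^{r-s}\,\mathscr Y(x[s]v,z).\eqno(*)$$
By Lemma \ref{filt}(ii) this applies to the module $I_\kk$.

\subsection{Vanishing on Stabilizers.}\label{vanish}

In this subsection $\a$ is still arbitrary. Let $v\in\VV$ have weight $d$, and suppose that $\a[t]v\subset\VV_j$. Set $c(xt^r)=\sigma^j(x[r]v)$ for $r\geq0$. This is zero for $r>d$, so $c$ extends to $\a[[t]]$.

\begin{lemma}
Let $f\in Y(\a)$ be homogeneous, let $\zeta\in\a^*[[t]]$ and let $\phi\in\kk[[t]]$. Then the function $c\bigl(\phi(t)\,df(\zeta(t))\bigr)$ vanishes at $\zeta$.
\end{lemma}

\begin{proof}
Fix any regular $\mu$ and work in $I_\kk$. With $\xi$ the universal arc through $\mu$, put
$$\zeta^z(t)=(z+t)^{-2}\,\xi(z+t),$$
expanded in powers of $t$.

Let $v'\in\VV_j$ have weight $e$. We claim that the coefficient of $z^{n-e-j}$ in $\mathscr Y(v',z)\mathbf 1$ lies in $F_n$. We claim also that its symbol is the coefficient of $z^{n-e-j}$ in $\sigma^j(v')(\zeta^z)$. Indeed, for a monomial with $j'\leq j$ factors, this coefficient is a combination of products of operators $x^i[1-n_i]$ applied to $\mathbf 1$, with $\sum_in_i=n-(j-j')$. The claim then follows from Lemma \ref{filt}(i), which says that on symbols $x(z)$ acts as $z^{-2}\langle\xi(z),x\rangle$.

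Now let $w$ be the coefficient of $z^{n-d-j}$ in $\mathscr Y(v,z)\mathbf 1$. Apply \ref{vacuum}$(*)$ to $\mathbf 1$, and use the claim for the vectors $x[s]v\in\VV_j$, which have weight $d-s$. This shows that $w$ has defect at most $n$. It also shows that, for $X\in\n$,
$$c_{w,n}(X)=\text{the coefficient of }z^{n-d-j}\text{ in }c\bigl(X(z+t)\bigr)(\zeta^z).$$
By Proposition \ref{endo} and Lemma \ref{obstr}(i), this cocycle is a coboundary.

Specialize $\xi$ to an element of $\a^*[t]$ with $\xi(0)=\mu$, and take $X=t^rdf(\xi(t))$ with $r\geq1$. The vector field $D(X)$ vanishes at the point $\xi$, hence so does $c_{w,n}(X)$. As $n$ is arbitrary, the Laurent polynomial $c(X(z+t))(\zeta^z)$ in $z$ is zero. Put $z=1$. This proves the lemma for
$$\zeta=(1+t)^{-2}\xi(1+t),\qquad\phi=(1+t)^{r+2\deg f-2}.$$

The assertion is linear in $\phi$, and it depends only on $\zeta$ and $\phi$ modulo $t^{d+1}$. By interpolation every class of $\zeta$ is obtained from some $\xi$. The above powers of $1+t$ span $\kk[t]/(t^{d+1})$. The lemma follows.
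\end{proof}

\subsection{Jets of the Slice.}\label{jets}

Assume (W) for the rest of this section. Let $\Sigma=\eta+V$ be the section and let $\mathbf A$ be the adjoint group of $\a$. The graded algebra $Y(\a)$ is polynomial. It has transcendence degree $\ell$, since there are no proper semi-invariants \cite[1.4]{FJ}. From now on $f_1,\dots,f_\ell$ denote free homogeneous generators of $Y(\a)$.

The $f_i$ are coordinates on $\Sigma$. Hence for $\xi\in\Sigma$ the $df_i(\xi)$ form a basis of $\a^\xi$, and
$$\a^*=V\oplus\a.\xi.\eqno(*)$$
It follows that $\mathbf A\Sigma$ is open in $\a^*$. Its complement has codimension at least $2$. Indeed a component of codimension one would be defined by a non-constant semi-invariant. This would be an invariant, so it would restrict to a non-constant polynomial on $\Sigma$ and would vanish somewhere on $\Sigma$.

Fix $d\ge0$ and set $\kk_d=\kk[t]/(t^{d+1})$. Put
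$$\mathscr X=\a^*\otimes\kk_d,\qquad\Sigma_d=\eta+V\otimes\kk_d,\qquad\mathscr X^0=\{\zeta\in\mathscr X\mid\zeta_0\in\mathbf A\Sigma\}.$$
The connected algebraic group $\mathbf G=\mathbf A\ltimes\exp(\a\otimes t\kk_d)$ acts on $\mathscr X$. It also acts on the finite dimensional subspace of $\VV$ of weight at most $d$. Both actions integrate that of $\a[t]$.

\begin{lemma}\leavevmode
\begin{enumerate}
\item[(i)] Each $\mathbf G$-orbit in $\mathscr X^0$ meets $\Sigma_d$ in exactly one point.
\item[(ii)] The stabilizer of $\zeta\in\Sigma_d$ in $\a\otimes\kk_d$ is spanned by the $t^rdf_i(\zeta(t))$ with $r\geq0$.
\item[(iii)] The $f_{i,(n)}$ with $n\geq0$ freely generate $(\gr\VV)^{\a[t]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the familiar argument for semisimple algebras; compare \cite{RT}.

(i) Use $\mathbf A$ to move $\zeta_0$ into $\Sigma$. By $(*)$ we may then use elements $\exp(xt^r)$ to move $\zeta_r$ into $V$, successively for $r=1,\dots,d$. Uniqueness holds because the $f_{i,(n)}$ with $n\leq d$ are invariant and are coordinates on $\Sigma_d$.

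(ii) These elements stabilize $\zeta$. The lowest non-zero coefficient of any element of the stabilizer lies in $\a^{\zeta_0}$. It can thus be removed by subtracting a combination of them, and we repeat.

(iii) By (i) an invariant function on $\mathscr X$ is determined by its restriction to $\Sigma_d$. So it is uniquely a polynomial in the $f_{i,(n)}$ with $n\le d$. Now let $d$ vary.
\end{proof}

\subsection{Integration along Orbits.}\label{integrate}

\begin{lemma}
Let $v\in\VV$ have weight $d$, and suppose that $\a[t]v\subset\VV_j$ with $j\geq0$. Then there is $v'\in\VV_j$ of weight $d$ such that $\a[t](v-v')\subset\VV_{j-1}$.
\end{lemma}

\begin{proof}
Since $\mathbf G$ is connected, it fixes $v$ modulo $\VV_j$. So we may define a regular function on $\mathbf G\times\mathscr X$ by
$$H(g,\zeta)=\sigma^j(g^{-1}v-v)(\zeta).$$
It satisfies $H(g'g,\zeta)=H(g',g\zeta)+H(g,\zeta)$.

Take $\zeta\in\Sigma_d$. On the stabilizer of $\zeta$ in $\mathbf G$, the function $H(\cdot,\zeta)$ is a homomorphism to the additive group. Its differential is zero by Lemmas \ref{vanish} and \ref{jets}(ii). Its image is thus finite, hence zero. By Lemma \ref{jets}(i), the formula
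$$s(g\zeta)=H(g,\zeta)\qquad(g\in\mathbf G,\ \zeta\in\Sigma_d)$$
therefore defines a function $s$ on $\mathscr X^0$.

Thus $H$ is constant on the fibres of the surjective morphism $\mathbf G\times\Sigma_d\to\mathscr X^0$. In characteristic zero it follows that it is the pullback of a rational function $s_1/s_2$, with $s_1,s_2\in\kk[\mathscr X]$ coprime. Then $s_1=s\,s_2$ at every point of $\mathscr X^0$, so every zero of $s_2$ in $\mathscr X^0$ is a zero of $s_1$. As the complement of $\mathscr X^0$ has codimension at least $2$, the polynomial $s_2$ must be constant. Hence $s$ is a polynomial.

The identity satisfied by $H$ gives $s(g\zeta)-s(\zeta)=H(g,\zeta)$ for all $g$ and $\zeta$. Differentiating, we obtain
$$(xt^r).s=\sigma^j(x[r]v)\qquad(x\in\a,\ r\geq0).$$
These equations still hold for the component of $s$ of degree $j$ and weight $d$. Take for $v'$ a lift of that component.
\end{proof}

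\subsection{The Feigin--Frenkel Theorem.}\label{FF}

\begin{thm}
Suppose that $\a$ satisfies {\rm(W)}. Let $f_1,\dots,f_\ell$ be free homogeneous generators of $Y(\a)$, of degrees $d_1,\dots,d_\ell$. Then there are $S_i\in\z(\widehat\a)$ of weight $d_i$ with symbol $f_{i,(0)}$. The algebra $\z(\widehat\a)$ is freely generated by the $T^nS_i$ with $1\le i\le\ell$ and $n\geq0$, and
$$\gr\z(\widehat\a)=(\gr\VV)^{\a[t]}.$$
\end{thm}

\begin{proof}
Let $v\in\VV_{d_i}$ be a lift of $f_{i,(0)}$ of weight $d_i$. Its symbol is invariant, so $\a[t]v\subset\VV_{d_i-1}$. Apply Lemma \ref{integrate} successively for $j=d_i-1,\dots,0$. This does not change the symbol, and it produces $S_i\in\z(\widehat\a)$.

The $T^nS_i$ lie in the commutative algebra $\z(\widehat\a)$. By Lemma \ref{jets}(iii) their symbols freely generate $(\gr\VV)^{\a[t]}$. This algebra contains $\gr\z(\widehat\a)$, and the remaining assertions follow.
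\end{proof}

\subsection{Singular Shifts.}\label{singular}

\begin{cor}
Under {\rm(W)} the elements of $\MM_\mu^0$ lift to pairwise commuting elements of $U(\a)$ for every $\mu\in\a^*$, regular or not.
\end{cor}

\begin{proof}
We use the evaluation map of \cite{R}. The rule $x[-n]\mapsto z^{-n}x+\delta_{n,1}\mu(x)$ defines an algebra homomorphism $U(t^{-1}\a[t^{-1}])\to U(\a)[z^{-1}]$. It carries $T$ to $-\partial_z$. So the images $S_i(z)$ of the $S_i$, together with all their derivatives, commute with one another. Expanding at $z=1$ shows that all the coefficients of the $S_i(z)$ commute.

The coefficient of $z^{-n}$ in $S_i(z)$ has filtration degree at most $n$. A monomial of $S_i$ with a factor $x[-r]$, $r\geq2$, contributes to it only in smaller degree. So its symbol in degree $n$ is the component of degree $n$ of $f_i(\mu+\xi)$. These components generate $\MM^0_\mu$.
\end{proof}

\section{The Biparabolic Case.}

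Let $\q$ be a biparabolic subalgebra of a simple Lie algebra $\mathfrak g$, and let $\q_\Lambda$ be its canonical truncation. Then $\q_\Lambda$ is algebraic and has no proper semi-invariants. The algebra $Y(\q_\Lambda)$ is the span of the semi-invariants of $S(\q)$ \cite[1.4]{FJ}.

\begin{thm}\leavevmode
\begin{enumerate}
\item[(i)] In every type, the shifts of the semi-invariants of $\q$ along a regular $\mu\in\q_\Lambda^*$ lift to pairwise commuting elements of $U(\q_\Lambda)$.
\item[(ii)] In types $A$ and $C$, the algebra which these shifts generate is the associated graded algebra of a commutative subalgebra of $U(\q_\Lambda)$.
\item[(iii)] In type $A$, Theorem \ref{FF} holds for $\q_\Lambda$, and the conclusion of (i) holds for all $\mu$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is a case of Theorem \ref{main}(i). In types $A$ and $C$ the algebra $Y(\q_\Lambda)$ is polynomial \cite{FJ0,J0}, so Corollary \ref{poly} gives (ii). In type $A$ there is also an adapted pair \cite{J1}. Hence (W) holds by \ref{slices}, and (iii) follows from Theorem \ref{FF} and Corollary \ref{singular}.
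\end{proof}

\textbf{Remark.} The proof of (iii) works in any type once $Y(\q_\Lambda)$ is polynomial and an adapted pair exists. It applies for instance to the maximal parabolics treated in \cite{FL}. In (i) and (ii) one may take for $\mu$ any of the forms $\eta$ which are described in \cite{FJ} as restrictions of regular nilpotent elements.

\appendix

\section{The Method in Degree Two.}

Here is a direct check on the value of $\kappa$. Replace it for the moment by any invariant symmetric form $\kappa'$. Let $f$ be a formal invariant at a regular $\mu$ and set $a=df(\mu)$. Let $(H^{ij})$ be the Hessian of $f$ at $\mu$ in a basis $(e_i)$ of $\a$. Up to a multiple of $\mathbf 1$, every lift of the coefficient of $z^2$ in $f(\xi(z))$ has the form
$$w=\Bigl(a[-1]+\tfrac12\sum_{i,j}H^{ij}e_i[0]e_j[0]+u[0]\Bigr)\mathbf 1,\qquad u\in\a.$$

Differentiating the invariance of $f$ gives $[x,a]+\sum_{i,j}H^{ij}\mu([x,e_i])e_j=0$ for all $x$. Applying this to the elements $[x,e_i]$ and taking the trace gives
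$$\sum_{i,j}H^{ij}\mu([[x,e_i],e_j])=\tr(\ad a\ad x).$$
It follows that $\bar x[r]w=0$ for $r\geq2$, and that
$$\bar x[1]w=\bigl(\kappa'(x,a)+\tfrac12\tr(\ad x\ad a)+\mu([x,u])\bigr)\mathbf 1.$$
For $\kappa'=\kappa$ we may take $u=0$. Conversely, if all the invariants of degree two lift, then $\kappa'=\kappa$ on $\a^\mu\times\a^\mu$.

\section{Index of Notations.}

\begin{tabular}{ll@{\qquad\qquad}ll}
\ref{slices}&$Y(\a),\ \Sigma$, (W)&\ref{homog}&$P_x,\ \theta_x,\ J_x,\ h_x$\\
\ref{shift}&$\widehat S_\mu,\ \MM_\mu,\ \MM^0_\mu$&\ref{param}&$\OO,\ \Phi_x$\\
\ref{level}&$\kappa,\ x[n],\ \VV,\ T,\ \z(\widehat\a)$&\ref{fock}&$\FF,\ \overline\Omega,\ \oint$\\
\ref{rings}&$R,\ \lambda,\ \KK$&\ref{anomaly}&$C_A,\ \delta\beta$\\
\ref{filt}&$\n,\ \bar x[r],\ I_R,\ F_d,\ \PP_R,\ D$&\ref{main}&$\mathscr A_\mu$\\
\ref{obstr}&$c_{w,d}$&\ref{vacuum}&$\VV_j,\ \sigma^j,\ f_{(n)},\ \mathscr Y$\\
\ref{generic}&$\p,\ \chi_i$&\ref{jets}&$\mathscr X,\ \Sigma_d,\ \mathbf G$
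\end{tabular}

\end{document}
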